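# Connected graphs are determined by their Ramsey graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fox, Grinshpun, Liebenau, Person and Szabó asked whether two non-isomorphic connected graphs can be Ramsey-equivalent. We prove that they cannot, for any number of colours. More generally, every graph that is Ramsey-equivalent to a connected graph $H$ has a component isomorphic to $H$.

## 1. Introduction

Fix $q\ge2$. A *colouring* is an edge-colouring with colours $1,\dots,q$. Write $G\to H$ if every colouring of $G$ has a monochromatic copy of $H$, not necessarily induced. Graphs $H$ and $H'$ are *$q$-equivalent* if $G\to H\iff G\to H'$ for all $G$. For $q=2$ this is the Ramsey equivalence of Szabó, Zumstein and Zürcher [13].

Fox, Grinshpun, Liebenau, Person and Szabó [7] proved that every graph Ramsey-equivalent to $K_k$ has $K_k$ as a component. They asked whether any two non-isomorphic connected graphs are Ramsey-equivalent. The main partial results are the following.

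- Equivalent graphs have the same clique number (Nešetřil and Rödl [8]) and the same chromatic number (Savery [12]).
- Stars, paths and connected graphs on at most five vertices are equivalent to no other connected graph (Axenovich, Rollin and Ueckerdt [1]).
- Two non-isomorphic 3-connected graphs are never equivalent (Clemens, Liebenau and Reding [5]).

In October 2026, Axenovich and Schmitteckert [2] settled the analogue for vertex colourings and recorded the original question as open. We answer it.

**Theorem 1.** *Let $q\ge2$ and let $H$ be connected. Every graph that is $q$-equivalent to $H$ has a component isomorphic to $H$. In particular, $q$-equivalent connected graphs are isomorphic.*

Further components cannot be excluded: $K_k$ and $K_k+K_{k-1}$ are 2-equivalent for $k\ge4$ [3]. The analogue for asymmetric pairs of connected graphs is false [4].

Theorem 1 follows from two constructions.

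**Theorem 2.** *Every graph $D$ containing a cycle has a connected subgraph $Z$ with the following property. For every subgraph $X$ of $D$ there is a graph $G\to X$ with a colouring in which every monochromatic component containing a copy of $Z$ is isomorphic to a component of $X$.*

**Theorem 3.** *For every tree $T$ with $k\ge1$ edges there is a graph $G\to T$ with a colouring in which every monochromatic component is isomorphic to $T$ or has at most $k$ vertices.*

**Proof of Theorem 1.** The case $H=K_1$ is trivial. Let $H'$ be equivalent to $H$, and let $D$ be their disjoint union.

Suppose $D$ has a cycle. Take $Z$ from Theorem 2. Among the components of $D$ that contain a copy of $Z$, let $C$ have the most edges. Suppose some $X\in\{H,H'\}$ has no component isomorphic to $C$. By maximality, $X$ contains no copy of $C$. Theorem 2 then gives $G\to X$ with $G\not\to C$, contradicting equivalence. So $C$ is a component of both graphs.

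Otherwise $H$ is a tree with $k\ge1$ edges and $H'$ is a forest. If no component of $H'$ is isomorphic to $H$, then by Theorem 3 all its components have at most $k$ vertices. Every colouring of the Cartesian product of $q$ copies of $K_k$ has a colour of average degree at least $k-1$. By Lemma 4 below, that colour contains every tree on at most $k$ vertices. So a union of sufficiently many disjoint copies of this product is Ramsey for $H'$. Colouring by coordinate shows that it is not Ramsey for $H$, a contradiction. ∎

**Outline.** Section 2 proves Theorem 3. For Theorem 2 we build a graph with an *intended* colouring in which copies of $X$ are isolated in colour 1. If a recolouring moves an edge of such a copy to another colour, a gadget extends that edge to a block of $D$. These blocks are then assembled into a monochromatic $D$.

The main difficulty is to avoid unwanted copies of $Z$ in the intended colouring. For this we define a lexicographic rank on 2-connected graphs and show that the gadgets strictly increase it. The only deep external input is the girth Ramsey theorem of Reiher and Rödl.

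**Conventions.** Sequences are compared lexicographically. An *ear* of a subgraph $P$ is a path with distinct ends in $P$ and with no edge or inner vertex in $P$.

Blocks include bridges. If each component of a graph is rooted, every block has a *root*, its vertex nearest to the root of the component. Every vertex is a non-root vertex of at most one block.

We often glue objects one at a time, each meeting the earlier ones inside a single earlier object. Such a sequence describes a tree, so it can be reordered to start with any member.

## 2. Trees

The first assertion below is the Erdős–Sós conjecture. We reproduce the recent counting proof due to GPT-6 Astra (see [6, 11]) in order to extract the second assertion. Riordan and Scott [11] determined the extremal graphs. Density arguments for Ramsey equivalence of trees appear in [1].

**Lemma 4.** *Let $T$ be a tree with $k\ge1$ edges and let $R$ be a $T$-free graph on $N$ vertices. Then $2e(R)\le(k-1)N$. If $k\ge2$, $R$ has maximum degree at most $\Delta$, and $m$ vertices of $R$ have degree different from $k-1$, then*
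$$2e(R)\le(k-1)N-\varepsilon m,\qquad\text{where }\varepsilon=\varepsilon(k,\Delta)>0.$$

*Proof.* Order $V(R)$ uniformly at random as $v_1,\dots,v_N$. For a rooted tree $S$, let $\tau(S)$ be the least $i$ such that $\{v_1,\dots,v_i\}$ contains a copy of $S$ rooted at $v_1$, or $\infty$ if there is none. Define
$$\beta(S)=\mathbb E\,\#\{i<\tau(S):v_i\sim v_1\},\qquad p(S)=\mathbb P\big(\tau(S)<\infty,\ v_{\tau(S)}\sim v_1\big).$$
We show $\beta(S)\le e(S)-1$ by induction. This is clear for a single edge.

Suppose the root is a leaf. Delete it and root the remaining tree $S'$ at its neighbour. If $v_i\sim v_1$ and $i<\tau(S)$, then after exchanging $v_1$ and $v_i$ we have $i\le\tau(S')$. Hence
$$\beta(S)\le\beta(S')+p(S').\tag{1}$$

Otherwise split $S$ at its root into nontrivial trees $S_1,S_2$. Indices $i\le\tau(S_1)$ contribute at most $\beta(S_1)+1$. For a counted index $i>\tau(S_1)$, write the ordering as $v_1\alpha\gamma\delta$, where $\alpha$ ends at position $\tau(S_1)$ and $\gamma$ ends at position $i$. In the ordering $v_1\gamma\alpha\delta$, the last position of $\gamma$ is counted by $\beta(S_2)$. This map on pairs (ordering, index) is injective, since $\alpha$ is the shortest initial segment of $\alpha\delta$ that together with $v_1$ contains a rooted $S_1$. So $\beta(S)\le\beta(S_1)+1+\beta(S_2)$, completing the induction.

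As $R$ is $T$-free, $2e(R)/N=\beta(T)\le k-1$.

For the second assertion, root $T$ at a leaf. Then (1) gives $2e(R)/N\le k-2+p(T')$. Condition on $v_1=v$, where $\deg v\ne k-1$. It suffices to show that the event defining $p(T')$ fails with probability at least $1/b!$, where $b=b(k,\Delta)$ bounds the size of a ball of radius $k$.

If no copy of $T'$ is rooted at $v$, the event always fails. Otherwise fix such a copy. It contains all neighbours of $v$, since $R$ is $T$-free. It has $k$ vertices, so it also contains a non-neighbour $u\ne v$. With probability at least $1/b!$, its vertices precede all other vertices within distance $k$ of $v$, with $u$ last among them. Then $v_{\tau(T')}=u$. ∎

**Proof of Theorem 3.** If $T$ is a star, take $G=K_{1,q(k-1)+1}$. Assume $T$ is not a star, so $k\ge3$.

Take a union of $k$-cliques, each assigned one of the $q$ colours, such that every vertex lies in exactly one clique of each colour and the vertex–clique incidence graph has sufficiently large girth. For example, use the cosets of the factors in a suitable finite quotient of the residually finite group $\mathbb Z_k*\dots*\mathbb Z_k$. Delete the edges of one clique of colour 1, and call the result $G_1$.

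Consider a colouring of $G_1$ with no monochromatic $T$. Any monochromatic $K_k$ is a monochromatic component, because $K_k$ with a pendent edge contains $T$. We claim that all the remaining cliques are monochromatic.

Summing Lemma 4 over the colours shows that only $O_{k,q}(1)$ vertices have degree other than $k-1$ in some colour. Let $v$ be at distance more than $k$ from all of them, and fix a colour. Suppose some $y$ is at distance two from $v$ in this colour. Let $\ell,x_1,x_2,x_3$ begin a longest path of $T$. Embed $T-\ell$ greedily with $x_1\mapsto v$ and $x_3\mapsto y$. Some neighbour of $v$ remains unused, which gives a copy of $T$. So there is no such $y$, and the component of $v$ in each colour is a $K_k$. Hence all $q$ cliques at $v$ are monochromatic.

Thus only $O_{k,q}(1)$ cliques are not monochromatic. Together with the deleted clique they span a forest in the incidence graph. If there are any, one of them meets the rest of this forest in at most one vertex. Each of its other vertices lies in $q-1$ monochromatic cliques, necessarily of distinct colours. So all further edges at such a vertex have the one remaining colour. This makes the clique monochromatic after all, proving the claim.

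Take $k+1$ disjoint copies of $G_1$ and choose a vertex of the deleted clique in each. Place a copy of $T$, in colour 1, on the chosen vertices. This defines $G$ and the required colouring. In a colouring of $G$ without a monochromatic $T$, the claim forces all new edges at any chosen vertex to have the same colour. The new tree is then monochromatic, a contradiction. ∎

## 3. The structure of $D$

The rest of the paper proves Theorem 2. We may assume that $D$ and $X$ have no isolated vertices, since isolated vertices can be added to $G$ at the end. Put $n=e(D)$.

### Explorations

Let $Y$ be 2-connected, with a nonempty set $M\subseteq V(Y)\cup E(Y)$ of *marks*. An *exploration* is a sequence $(C_1,t_1),\dots,(C_m,t_m)$ such that:

- each $C_i$ is an edge or a cycle of $Y$;
- for $i>1$, $C_i$ shares an edge with an earlier term;
- the $t_i$ are distinct marks, and $t_i$ lies on $C_i$.

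Its *cost* is $(e(C_1),\dots,e(C_m),\infty)$. Let $\operatorname{val}(Y,M)$ be the least cost. An optimal exploration starts with an edge.

**Lemma 5.** *Let $(Y,M)$ and $(Q,M')$ be marked 2-connected graphs, and let $P\subseteq Q$ contain the first edge of an optimal exploration of $Y$. Suppose that:*

1. *every mark of $M$ on $P$ belongs to $M'$;*
2. *some mark of $M'$ is not a mark of $M$ on $P$ (call such marks lost);*
3. *whenever a cycle $C\not\subseteq P$ of $Y$ contains an edge $f$ of $P$, some edge or cycle of $Q$ with fewer edges than $C$ contains $f$ and a lost mark.*

*Then $\operatorname{val}(Q,M')<\operatorname{val}(Y,M)$.*

*Proof.* If the exploration stays in $P$, extend it in $Q$ by a cycle through its first edge and a lost mark. Otherwise let $C_i$ be its first term not in $P$. It shares an edge $f$ with an earlier term. Replace $C_i$ using condition 3, and stop there. In both cases we get a cheaper exploration of $Q$. ∎

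Put $\sigma(Y)=\operatorname{val}(Y,E(Y))$. By Lemma 5, $Y\subsetneq Q$ implies $\sigma(Q)<\sigma(Y)$.

### Atoms

Call a graph *inseparable* if it is 2-connected and stays connected when both ends of any edge are deleted. Splitting repeatedly at cut vertices and at such edges writes $D$ as the union of a sequence of *atoms*. Each atom is an edge or an inseparable graph. It meets the union of the earlier atoms in its *base*, which is empty, a vertex, or an edge with its ends. Its other vertices are *new*, and it has at least one.

Let $A$ be an inseparable subgraph of $D$ with $\sigma(A)$ least. Call a graph *tame* if all its inseparable subgraphs with at most $n$ edges have $\sigma\ge\sigma(A)$. Subgraphs of $D$ are tame.

**Lemma 6.** *If two tame graphs are glued along nothing, a vertex or an edge, then the result is tame, and each copy of $A$ in it lies in one of the two graphs.*

*Proof.* Let $Y$ be an inseparable subgraph with at most $n$ edges that lies in neither graph. Then the gluing is along an edge $uv$, the pair $\{u,v\}$ separates $Y$, and $uv\notin E(Y)$. Let $P$ be the subgraph of $Y$ induced by $u,v$ and one component of $Y-u-v$, chosen to contain the first edge of an optimal exploration.

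The graph $Q=P+uv$ is 2-connected, lies in one of the two graphs, and has fewer edges than $Y$. It is inseparable: $Q-u-v$ is connected, and if the ends of another edge separated $Q$, they would separate $Y$. A cycle that uses an edge of $P$ and leaves $P$ can be shortened using $uv$. Lemma 5 gives $\sigma(Y)>\sigma(Q)\ge\sigma(A)$. ∎

Consequently, in any decomposition of $D$ or of one of its blocks into atoms, every copy of $A$ is an atom. Also, if $A$ is not a triangle, every edge of $A$ is disjoint from some other edge of $A$.

**Lemma 7.**

*(a) There is an independent set $I_0\subseteq V(D)$ with at most one vertex in each atom and exactly one in each copy of $A$.*

*(b) There is a spanning forest $F_0$ of $D$ that contains an edge of each copy of $A$ and whose trees are induced subgraphs of $D$.*

*Proof.* Process the atoms in order. For (a), when a copy of $A$ has no vertex of $I_0$ in its base, add one of its new vertices.

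For (b), consider a copy of $A$ whose base is not an edge of $F_0$. If it has an edge with two new ends, add that edge. Otherwise it is a triangle $uvw$ with base $uv$. Here $u$ and $v$ lie in different trees, and we add $uw$. The trees remain induced. ∎

### The graph $K$

If $A$ is not a triangle, put $K=A$. If it is, let $D_\triangle$ be the union of the triangles of $D$, and let $K$ be a block of $D_\triangle$ with the most edges. Every copy of $K$ in $D$ is then a block of $D_\triangle$. In both cases $K$ is a 2-connected union of copies of $A$.

We are in **Case I** if every edge of $K$ lies in a triangle of $K$, and any two triangles of $K$ are linked by a sequence of triangles in which consecutive ones share an edge. Otherwise we are in **Case II**.

**Lemma 8.** *There is an independent set $I\subseteq V(D)$ meeting every copy of $K$ such that, in Case II, the edges incident with $I$ form a forest.*

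*Proof.* In Case I take $I_0$. Assume Case II.

Suppose $K=A$. No edge of $A$ has both ends adjacent to all other vertices, as that would give Case I. So in the construction of $I_0$ we can always choose a vertex with at most one neighbour in the base. The edges at $I_0$ added by an atom then form a star with at most one old vertex. Hence we obtain a forest.

Suppose instead that $A$ is a triangle. No vertex lies in all triangles of $K$, as that too would give Case I. Root the components of $D_\triangle$ and process the copies of $K$ away from the roots. If the root of a copy is not in $I$, *choose* a triangle of the copy avoiding its root, and add to $I$ a new vertex of that triangle. Each copy of $K$ now contains exactly one vertex of $I$, and the chosen triangles are vertex-disjoint. Unchosen atoms have no new vertex in $I$. So each atom has at most one vertex in $I$, and $I$ is independent.

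Add the atoms in order. A cycle of edges at $I$ could only arise from a chosen triangle $zpp'$ with base $pp'$, where both $p$ and $p'$ already have neighbours in $I$. Let $Q$ be the first atom containing $pp'$, with $p'$ new in $Q$, say. The atom $Q$ is not chosen, since it meets $zpp'$.

The earlier neighbour $y\in I$ of $p'$ lies in $Q$, since otherwise its chosen triangle would contain $p'$. So $y$ lies in the base of $Q$. It is adjacent to $p$ as well: either $p$ is also in the base, or $p$ is new in $Q$ and the same argument applies. Then $ypp'$ and $zpp'$ lie in one copy of $K$, which has two vertices in $I$. This is a contradiction. ∎

### Rank

A graph is *heavy* if it is 2-connected and contains $K$. The other blocks of $D$ are *light*. We give each heavy graph $Y$ a *signature* $\operatorname{sig}(Y)$ and a *nucleus* $N(Y)$.

In Case I the signature is empty and $N(Y)=K$.

For Case II, let $N$ be an edge or a 2-connected graph. An *$N$-ring of length $\ell$* is a union of copies $N^1,\dots,N^\ell$ of $N$, not all equal, such that some $\ell$-cycle has its $i$th edge in $N^i$ for each $i$. A ring is 2-connected and has more edges than $N$. For each $N$, fix a list of the isomorphism types of $N$-rings, in nondecreasing order of their least possible length.

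Put $N_0=K_2$. Let $N_{i+1}$ be the first $N_i$-ring on the list that occurs in $Y$, and stop at $N_h$ when $Y$ contains no $N_h$-ring. Set $N(Y)=N_h$. The signature is the sequence of list positions of $N_1,\dots,N_h$, followed by $\infty$.

In both cases, let $M(Y)$ consist of the vertices and edges of all copies of $N(Y)$ in $Y$. The *rank* of $Y$ is
$$\rho(Y)=\big(\operatorname{sig}(Y),\ \operatorname{val}(Y,M(Y)),\ -e(Y)\big).$$
Passing to a supergraph cannot increase the signature. If the signature is unchanged, then so is the nucleus, and the second coordinate cannot increase. So for heavy graphs,
$$Y\subsetneq Y'\ \Longrightarrow\ \rho(Y')<\rho(Y).\tag{2}$$

An edge $ab$ of a heavy block $Q$ of $D$ is *good* if it lies in a copy of $N(Q)$ in $Q$, and no copy of $N(Q)$ in $Q-ab$ contains $a$ or $b$.

**Lemma 9.** *For every vertex $r$ of a heavy block $Q$, some good edge avoids $r$.*

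*Proof.* In Case II there are no $N(Q)$-rings in $Q$, so the copies of $N(Q)$ are the blocks of their union. The same holds in Case I when $A$ is a triangle. Root a component of this union, at $r$ if it contains $r$. Take a block with no child blocks, and in it an edge avoiding its root.

In the remaining case, $N(Q)=A$ is not a triangle. List the atoms of $Q$ starting with one that contains $r$. In the last copy of $A$, take an edge avoiding the base, or avoiding $r$ if this copy is the first atom. ∎

## 4. Systems

A hypergraph is *linear* if two edges share at most one vertex. A family of hypergraphs is a *forest of copies* if it can be listed so that each member meets the union of the earlier ones in at most one vertex, or exactly in one common edge. We use the ordered form of the girth Ramsey theorem of Reiher and Rödl [9], as stated in [10, Theorem 3.1].

**Girth Ramsey theorem.** *For every ordered linear uniform hypergraph $F$ and all $r,m$, there are an ordered linear hypergraph and a family $\mathcal H$ of ordered copies of $F$ in it with the following properties. Every $r$-colouring of the edges makes some member of $\mathcal H$ monochromatic. For every $\mathcal N\subseteq\mathcal H$ with $2\le|\mathcal N|\le m$, there is $\mathcal X\subseteq\mathcal H$ with $|\mathcal X|\le|\mathcal N|-2$ such that $\mathcal N\cup\mathcal X$ is a forest of copies.*

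Fix a coloured graph $U$. A *pattern* of arity $k\ge2$ is a coloured graph on a subset of $[k]\times V(U)$, with no edge inside any set $\{i\}\times V(U)$. Patterns with different names are regarded as different.

A *system* $S$ consists of finitely many *points* and *links*. A link is a pattern of arity $k$ together with a $k$-tuple of points. We require that two links share at most one point, and that the points can be ordered so that all tuples are strictly increasing.

The coloured graph $|S|$ has a copy of $U$ at each point and a copy of the pattern on each link. Its vertices are the pairs $(p,u)$ with $p$ a point and $u\in V(U)$. We call $u$ the *type* of the vertex. Gluing two systems along nothing, a point or a link gives a system.

**Lemma 10.** *For every system $F$, pattern $P$ and integer $m\ge2$, there is a system $S$ that is a union of copies of $F$, such that:*

1. *any at most $m$ of these copies are among at most $2m$ copies that are glued one at a time along nothing, a point or a $P$-link;*
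2. *for every recolouring of $|S|$, there is one of these copies in which all $P$-links, together with the copies of $U$ at their points, are coloured alike.*

*Proof.* Apply the girth Ramsey theorem to the ordered hypergraph of $P$-links on the points of $F$. Let $r$ be the number of colourings of a $P$-link together with its points. Put the whole system $F$ on each member of $\mathcal H$. Two members share at most one point or exactly one $P$-link, so the result is a system. ∎

## 5. Gadgets

The next construction is a sparse form of the colour focusing of [7]. Let $j$ be a colour, and let $(P,T)$ be one of the following:

- a light block $P$ of $D$, with $T$ a single vertex of it;
- $P=Q-ab$ and $T=\{a,b\}$, where $ab$ is a good edge of a heavy block $Q$.

In this section, systems are taken over the edgeless graph on $V(P)$, and types are called *roles*. Regard $P$, in colour $j$, as a pattern with $T$ at the first point and each other vertex at its own point. Its links are called *petals*. The copies of $T$ are *terminal sets*, the edges meeting them are *terminal edges*, and all vertices outside them are *ordinary*.

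For each edge $tw$ of $P$ with $t\in T$, and each colour $i\ne j$, define a *frame* as follows. Put the vertices of $D$ at distinct points. Give the vertices of $I$ role $t$ and the others role $w$. Extend each edge at $I$ to its own petal, using new points. Make each edge of $D-I$ a one-edge link of colour $i$, and call these edges *passive*.

Apply Lemma 10 to the disjoint union of the frames, with the petal pattern and $m=n$. Let $\Phi(P,T,j)$ be the resulting coloured graph, with isolated vertices removed. It has the following property.

**(F0)** If a recolouring of $\Phi(P,T,j)$ has no monochromatic $D$ and changes no passive edge, then all terminal edges of some petal have colour $j$.

Indeed, take a copy of the union of the frames in which all petals are coloured alike. If $tw$ had colour $i\ne j$ in these petals, the corresponding frame would contain a monochromatic $D$.

Any $n$ edges of $\Phi(P,T,j)$ lie in a *frame forest*. This is a union of frames in which each frame meets the earlier ones in nothing, an ordinary vertex, a terminal set or a petal. Frame forests have two further properties.

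**(F1)** There is a tree decomposition in which each petal is a bag. This bag meets each neighbouring bag in at most one vertex, or in a subset of $T\cup\{w\}$ for some neighbour $w$ of $T$ in the petal.

**(F2)** In Case II, the incidence graph of points and petals is a forest.

For a single frame, (F1) holds with one central bag consisting of $D$ and the terminal sets, and (F2) is Lemma 8. Both properties survive the permitted gluings.

Now let $r$ be a vertex of a heavy block $Q$. Choose a good edge $ab$ avoiding $r$ and form $\Phi(Q-ab,\{a,b\},j)$. For each passive edge, add a copy of $Q-ab$ in colour $j$ with $a,b$ at the ends of that edge. The other vertices of this copy are new and count as ordinary. We call the copy a *shadow*. The result is the *gadget* $J(Q,r,j)$.

**Lemma 11.**

*(a) The passive edges of $\Phi(P,T,j)$ contain no copy of $K$.*

*(b) A gadget with its terminal pairs deleted is tame.*

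*(c) If $P$ is a light block, then $\Phi(P,T,j)$ is tame and has no monochromatic $K$.*

*Proof.* It suffices to consider frame forests. Each copy of $D-I$ meets the earlier frames in at most one vertex and contains no $K$. This gives (a).

With the terminal pairs deleted, a frame forest is built from subgraphs of $D$ by gluing along at most one vertex at a time. Adding a shadow glues on $Q$ along an edge. Lemma 6 gives (b).

In (c), a frame forest is built from petals and copies of $D$ by gluing along nothing, vertices and edges. So it is tame. Moreover, each triangle of colour $j$ lies in a petal, since the edges at $I$ form a bipartite graph. Petals are edge-disjoint, so in Case I any copy of $K$ in colour $j$ would lie in one petal. In Case II the same follows from (F2). But $P$ is light. ∎

The *main part* of a gadget is the union of its petals and shadows. A *$Q$-web* is a union of copies of main parts of gadgets for $Q$, possibly with different choices of $r$, such that:

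- no ordinary vertex of one copy lies in another copy;
- every ear of a copy joins the two vertices of one of its terminal pairs.

The next lemma is the key property of the rank.

**Lemma 12.** *If $Y$ is a heavy subgraph of a $Q$-web and $e(Y)\le n$, then $\rho(Y)>\rho(Q)$.*

*Proof.* We may replace each gadget by a frame forest with its shadows. Call petals and shadows *pieces*. The pieces are edge-disjoint. Each is a copy of $Q-ab$ for a good edge $ab$, and we call $a,b$ its *ends*.

*Step 1: ears.* An ear of a shadow joins its ends. By (F1) and the definition of a web, an ear of a petal either joins its ends, or joins an end to a neighbour $w$ of $a$ or $b$.

No ear of a piece has length one. Indeed, two petals share at most a terminal pair or one vertex, the ends of a piece are non-adjacent in the web, and every edge of a shadow has a vertex private to that shadow.

An ear of a petal $P$ from an end to an ordinary vertex $w$ has length at least three. Suppose instead that it is $wva$. The edge $va$ lies in a petal, so neither $v$ nor $w$ is private to a shadow. Hence $wv$ lies in a petal $P'$, which meets $P$ only in $w$. A path in $P$ from $w$ to $a$, followed by $av$, is then an ear of $P'$ between two ordinary vertices. This is impossible.

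*Step 2: every copy of $N(Q)$ lies in a piece, and $\operatorname{sig}(Y)\ge\operatorname{sig}(Q)$.* By Step 1 every triangle lies in a piece. This settles Case I.

In Case II, every cycle not contained in a piece consists of a path between the ends of some piece and one ear of that piece. This is clear if the cycle uses a shadow, and otherwise follows from (F2).

Let $N_0,\dots,N_h$ be the sequence defining $N(Q)$. Suppose every copy of $N_i$ lies in a piece, as is true for $i=0$. Consider an $N_i$-ring of length $\ell$ not contained in a piece. Its cycle is not contained in a piece either. So the cycle contains a path of length at most $\ell-2$ between the ends $a,b$ of a piece. The copies of $N_i$ assigned to this path lie in that piece. Together with a copy of $N_i$ through $ab$, they form an $N_i$-ring in $Q$ of length less than $\ell$.

For $i=h$ this is impossible. For $i<h$, taking $\ell$ least possible shows that our ring comes after $N_{i+1}$ on the list. Thus every copy of $N_{i+1}$ lies in a piece, and no earlier $N_i$-ring occurs in the web. Induction completes Step 2.

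*Step 3: marks.* We may now assume $\operatorname{sig}(Y)=\operatorname{sig}(Q)$, so that $N(Y)=N(Q)$. Let $P=Q-ab$ be the piece containing the first edge of an optimal exploration of $(Y,M(Y))$. We verify the hypotheses of Lemma 5.

By Step 2 and goodness, each copy of the nucleus lies in a piece and avoids its ends. So marked edges of $P$ are marked in $Q$. The ends of $P$ are marked in $Q$ in any case. Any other marked vertex of $P$ gets its mark inside $P$, or, if $P$ is a petal, inside another petal of the same gadget, where it has the same role. So it too is marked in $Q$.

The mark $ab$ is lost. If $P$ is a petal, then $a$ and $b$ are also lost, because they are ends of every piece containing them.

Let $C\not\subseteq P$ be a cycle through an edge $f$ of $P$. If $P$ is a shadow, replace the ear in $C$ by $ab$. If $P$ is a petal and $f$ meets $\{a,b\}$, use the edge $f$ itself.

In the remaining case, Step 1 lets us replace each ear in $C$ by a shorter path in $Q$ whose edges all meet $\{a,b\}$. This gives a shorter closed walk that uses $f$ exactly once, and hence a shorter cycle through $f$. That cycle contains $a$ or $b$, as otherwise it would be a proper subgraph of $C$.

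Lemma 5 now gives $\rho(Y)>\rho(Q)$. ∎

## 6. The construction

### The graph $Z$

A *chain* is a sequence $Y_1,\dots,Y_m$ of heavy graphs in which each term after the first meets the union of the earlier terms in exactly one vertex. Its cost is $(\rho(Y_1),\dots,\rho(Y_m),\infty)$. Choose a chain of least cost in $D$. Let $Z$ be its union and $B$ its first term. Thus $B$ has least rank among the heavy subgraphs of $D$.

A *cluster* is a component of the union of the heavy blocks of $D$. A chain of least cost consists of blocks: by (2), replacing its first non-block by the block containing it would lower the cost. Extending a chain also lowers its cost. Hence
$$\text{the union of any least-cost chain in }D\text{ is a whole cluster.}\tag{3}$$

Root the components of $D$. In each cluster $\Lambda$, choose a block $Q_\Lambda$ whose non-root vertices lie in no other heavy block. Let $s_\Lambda$ be its root. Let $L_\Lambda$ be $\Lambda$ with the non-root vertices of $Q_\Lambda$ deleted. It is connected, and may be a single vertex.

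### The graph $U$ and the patterns

Let $U$ be the disjoint union of:

- a copy $L_\Lambda^j$ of $L_\Lambda$ in colour $j$, for each cluster $\Lambda$ and each $j\ge2$;
- a copy $X_\varphi$ of $X$ in colour 1, for each map $\varphi$ from $\{2,\dots,q\}$ to the set of clusters.

The graphs $L_\Lambda^j$ are *loads*, and their vertices are the *open* types.

For all open $s,t$ and each colour $i$, there are two one-edge patterns of colour $i$. The *auxiliary* edge $\operatorname{aux}(s,i)$ has both ends of type $s$. The *free* edge $\operatorname{free}(s,t,i)$ has first end of type $s$ and second end of type $t$.

The *main patterns* are listed below. Each has a *main colour* $j$. Every vertex has its own point, except that a terminal pair shares a point. The points are ordered arbitrarily.

**(P1)** For a vertex $s$ of a load of colour other than $j$, and a block $Q\not\cong B$ of $D$: a copy of $Q$ in colour $j$, with all vertices of type $s$.

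**(P2)** For a vertex $s$ and an edge $uv$ of a load of colour other than $j$, and $r\in V(B)$: the gadget $J(B,r,j)$, with terminal pairs of types $u,v$ and ordinary vertices of type $s$.

**(P3)** For $j\ge2$, a light block $Q$ with root $r$, and a map $\theta:V(Q)\to V(U)$ with $\theta(v)$ open for all $v\ne r$: the graph $\Phi(Q,\{r\},j)$, with vertices of role $v$ given type $\theta(v)$.

**(P4)** For $j\ge2$, an edge $uv$ of some $X_\varphi$, and $\Lambda=\varphi(j)$: the gadget $J(Q_\Lambda,s_\Lambda,j)$, with terminal pairs of types $u,v$. Its ordinary vertices have as type the copy of $s_\Lambda$ in $L_\Lambda^j$.

At each edge of a main pattern we declare some colours *barred*.

- At a terminal edge, no colour is barred.
- At any other edge of (P3), all colours but its own are barred.
- At any other edge of (P1), (P2) or (P4), all colours but its own and the main colour are barred.

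### Admissible systems

To *realise* a graph means to form a system by putting its vertices at distinct points and each of its edges in its own link, all other points of these links being new.

A *cell* is a realisation of a 2-connected atom of $D$, called its *core*. We require that the core contains no monochromatic $A$, and that one of the following holds.

**(C1)** All core edges are auxiliary.

**(C2)** The core edges at one vertex are free and have the same colour. The others are auxiliary.

**(C3)** For some colour $i$, each core edge is either free of colour $i$, or an edge of a main link at which $i$ is barred. The latter edges form a forest whose trees are induced in the core.

A system is *admissible* if it is built from single points, single links and cells, glued one at a time along nothing, a point or a link. Gluing two admissible systems in one of these ways gives an admissible system.

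A *rule* is a recolouring of $U$ and of every pattern. It induces a recolouring of every system. We prove the following two statements in Sections 7 and 8.

**Proposition 13.** *Under every rule, some admissible system contains a monochromatic $X$.*

**Proposition 14.** *In the intended colouring of an admissible system, every monochromatic $Z$ lies in a copy of some $X_\varphi$ at a point.*

**Proof of Theorem 2.** There are finitely many rules. Take the disjoint union of one system from Proposition 13 for each rule. At each of its points, glue on a link of one fixed pattern by its first point. Call this admissible system $S_0$.

Suppose a recolouring of $|S_0|$ colours all links of the same pattern alike, including their points. Then it colours all the original points alike, and so follows a rule on the original disjoint union. It therefore has a monochromatic $X$.

Let $P_1,\dots,P_p$ be the patterns occurring in $S_0$, and put $m_i=3^{p-i}n$. Obtain $S_i$ by applying Lemma 10 to $S_{i-1}$, $P_i$ and $m_i$. Put $G=|S_p|$. Using Lemma 10(2) for $i=p,\dots,1$ shows that $G\to X$.

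We claim that any at most $m_i$ links of $S_i$ form a subsystem of an admissible system. This is clear for $i=0$. For $i\ge1$, the links lie in at most $2m_i$ copies of $S_{i-1}$, glued as in Lemma 10(1). In each copy, the given links and the gluing links number at most $3m_i=m_{i-1}$. By induction they lie in an admissible system, to which we add any missing gluing points. Gluing these systems proves the claim.

So every monochromatic $Z$ in the intended colouring of $G$ occurs, with the same colour and types, in an admissible system. By Proposition 14 it has colour 1 and types in some $X_\varphi$. No link has an edge of colour 1 at a vertex of such a type. The monochromatic component containing $Z$ is therefore a component of a copy of $X$. ∎

## 7. Proof of Proposition 13

Suppose a rule $\chi$ gives no monochromatic $X$, and hence no monochromatic $D$, in any admissible system.

**Step 1. After permuting the colours of $\chi$, no edge receives a barred colour.**

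Let $s$ be open and $i\ne i'$. Realise $D$ using $\operatorname{aux}(s,i)$ for the edges at $I_0$ and $\operatorname{aux}(s,i')$ for the others. By Lemma 7(a), each 2-connected atom gives a cell, so this system is admissible. Hence $\chi$ gives the two patterns different colours. So $\pi_s(i)=\chi(\operatorname{aux}(s,i))$ defines a permutation of the colours.

Next give the vertices of $I_0$ type $s$ and put them first, and give all other vertices type $t$. Use $\operatorname{free}(s,t,i)$ for the edges at $I_0$ and $\operatorname{aux}(t,i')$ for the others. This is admissible by (C1) and (C2), for every $i'\ne i$. Therefore $\chi(\operatorname{free}(s,t,i))=\pi_t(i)$.

Giving $I_0$ type $t$ and putting it last shows in the same way that this colour equals $\pi_s(i)$. So all the permutations agree, and we may assume they are the identity. Free edges then keep their colours.

Finally, let $i$ be barred at an edge $f$ of a main pattern. The ends of $f$ have open types. Realise the forest $F_0$ of Lemma 7(b) by copies of $f$, alternating the two ends of $f$ along each tree. Give isolated vertices of $F_0$ any open type. Order the points compatibly with these links, and realise the other edges of $D$ by free edges of colour $i$. This system is admissible by (C3). Hence $\chi(f)\ne i$.

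**Step 2. Suppose that in a link (P2) or (P4), built from $J(Q,r,j)$, the edge $uv$ of $U$ has $\chi(uv)=j$. Then the link with its points contains a copy of $Q$ in colour $j$ under $\chi$, with $r$ at an ordinary vertex.**

By Step 1, all non-terminal edges of petals and shadows have colour $j$, and each passive edge keeps its colour or receives $j$. If a passive edge receives $j$, it completes its shadow to $Q$. Otherwise (F0) gives a petal entirely of colour $j$. The edge of $U$ on its terminal pair completes it to $Q$.

**Step 3. The rule changes no edge of a load.**

Suppose an edge $uv$ of a load of colour $i$ receives colour $j\ne i$. We embed $D$ in colour $j$ block by block, moving away from the roots and using only types from this load.

Suppose the root of the next block $Q$ has been embedded with type $s$. If $Q\not\cong B$, glue on a link (P1) at that point. If $Q\cong B$, take a link (P2), find a copy of $Q$ in it by Step 2, and glue at the point of its root. The result is an admissible system with a monochromatic $D$, a contradiction.

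**Step 4. Assembling $D$.**

Every $X_\varphi$ has an edge that $\chi$ does not colour 1. We claim that there is a colour $j\ge2$ such that, for every cluster $\Lambda$, some $X_\varphi$ with $\varphi(j)=\Lambda$ has an edge of colour $j$. Otherwise choose a failing cluster $\varphi(j)$ for each $j\ge2$. The resulting $X_\varphi$ would lie entirely in colour 1.

Fix this $j$. For each $\Lambda$, Step 2 gives a copy of $Q_\Lambda$ in colour $j$ in a link (P4) with its points. By Step 3, the load at the point of its root extends it to a copy of $\Lambda$ in colour $j$. All vertices of this copy have open types, except possibly two non-root vertices of $Q_\Lambda$.

Take these systems disjointly. Represent each vertex of $D$ outside the clusters by a vertex of open type at a new point. Every non-root vertex of a light block now has an open type, since it is not a non-root vertex of any $Q_\Lambda$.

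So for each light block there is a pattern (P3) with exactly the required types. By Step 1 and (F0), it has a petal entirely of colour $j$. Identify the points of that petal with the points representing the vertices of the block.

The incidence graph between the light blocks on one side, and the clusters and remaining vertices on the other, is a forest. So every identification glues two separate systems at a point. We obtain an admissible system with a monochromatic $D$, a contradiction. ∎

## 8. Proof of Proposition 14

All colours in this section are intended colours.

The graph of an admissible system has a tree decomposition whose bags are the copies of $U$, the links and the cores. To build it, add the cells one at a time. A cell glued at a point can be added by first adding one of its links through that point. A cell glued along a link is added by attaching its core to that link, and its other links to the core. Each new copy of $U$ is attached to a link through its point, and a link glued at a point is attached to the copy of $U$ there.

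Apart from empty intersections, adjacent bags meet in one of two ways.

- A core meets a link of its cell in one edge, which is not a terminal edge.
- A copy of $U$ meets a link in one vertex or in a terminal pair. Such a pair is an edge of that copy of $U$.

An ear of a bag runs within one branch of the tree, so its ends lie in one such intersection.

**Claim 1.** *Every path joining the ends of a free edge of colour $i$ contains a free edge of colour $i$.*

Take a shortest counterexample, joining the ends of a free edge $f$. It runs through a core containing $f$. Cutting it at the vertices of that core gives a path of length at least two in the core, which avoids $f$ and joins its ends. By (C2) or (C3), this core path contains a free edge of colour $i$. The corresponding segment is a shorter counterexample.

**Claim 2.** *If an ear of a main link runs through a core attached along $f$, then it contains a free edge whose colour is barred at $f$.*

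The cell is of kind (C3). Its main edges form a forest, so the corresponding path in the core contains a free edge. Apply Claim 1 to that segment.

**Claim 3.** *Let $Y$ be a heavy subgraph of colour $j$ with at most $n$ edges. Then $Y$ lies in one of the following:*

- *a copy of $U$;*
- *a link (P1) of main colour $j$;*
- *a $B$-web formed by links (P2) of main colour $j$;*
- *a $Q_{\varphi(j)}$-web formed by links (P4) of main colour $j$ with the same $\varphi$.*

Suppose first that $Y$ has an edge in a copy of $U$ and an edge outside it. Take a cycle through both. Its ears on that copy join terminal pairs, which are edges of $U$. So all its vertices in the copy lie in one component of $U$, which has colour $j$. Each ear begins with a terminal edge. But terminal edges of (P2) and (P4) never have the colour of the component containing their terminal pair. This is a contradiction, so we may assume that $Y$ has no edge in any copy of $U$.

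Suppose next that $Y$ has an edge in a link (P1), (P2) or (P4) of main colour $j$. The colour $j$ is barred nowhere on this link. By Claim 2, no ear of colour $j$ leaves it through a core. For (P1), it follows that $Y$ lies in the link.

For (P2) and (P4), every edge of $Y$ outside the link lies on an ear joining a terminal pair. This ear is a concatenation of ears of the adjacent copy of $U$. Each of these enters a link of main colour $j$ through a terminal pair in the same component of $U$. Those links are of the same kind as the first, with the same $\varphi$ in the case (P4). Repeating the argument along the tree covers $Y$ by such links, joined only through terminal pairs. Their main parts form a web.

In the remaining case, take a copy of $K$ in $Y$. It has no edge in a copy of $U$ and no terminal edge of a gadget. Delete all edges of the copies of $U$, and delete the terminal pairs from each gadget. By Lemma 11, what remains is built from tame graphs by gluing along nothing, vertices and edges.

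By Lemma 6, each copy of $A$ in our $K$ lies in a core or a link. Cores contain no monochromatic $A$, so all edges of $K$ lie in main links. By Claim 2, $K$ lies in a single main link. This link is of kind (P3) or has main colour other than $j$, contradicting Lemma 11. This proves Claim 3.

Now let $Y_1,\dots,Y_m$ be the chain of a copy of $Z$ in colour $j$. The graph $Y_1\cong B$ has least rank among the heavy subgraphs of $D$. So it lies in no web, by Lemma 12, and in no link (P1), by (2). It therefore lies in a copy of $U$.

If $Y_1$ lies in some $X_\varphi$, then so does $Z$, since no edge of colour 1 leaves that copy.

Otherwise $Y_1$ lies in a copy $L$ of a load $L_\Lambda^j$. By (3), some term of the chain is not contained in $L$. Let $Y_i$ be the first such term, and let $v\in V(L)$ be the vertex it shares with the earlier terms.

Since $L$ is a component of its copy of $U$, the graph $Y_i$ lies in no copy of $U$. Links (P1) and (P2) of main colour $j$ have no vertex with a type in a load of colour $j$. By Claim 3, $Y_i$ lies in a web of links (P4). The type of $v$ shows that this is a $Q_\Lambda$-web and that $v$ is the copy of $s_\Lambda$ in $L$. Lemma 12 gives $\rho(Q_\Lambda)<\rho(Y_i)$.

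Identify $L$ with $L_\Lambda\subseteq D$. Then $Y_1,\dots,Y_{i-1},Q_\Lambda$ is a chain in $D$ of smaller cost than the chain defining $Z$. This contradiction proves Proposition 14, and completes the proofs of Theorems 2 and 1. ∎
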